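# Heights of prime ideals in fully bounded noetherian rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every prime ideal of a fully bounded noetherian ring is shown to have finite height. A principal ideal theorem is proved for arbitrary regular elements of a prime ring of this kind. Further results concern factorizations, completions and links.

## Introduction

By Krull's theorem, the prime ideals of a commutative noetherian ring have finite height, and so satisfy the descending chain condition. Small extended this to noetherian PI rings [**Sm**]. It also holds for rings with enough normal elements, through Jategaonkar's principal ideal theorem [**MR**, §4.1]. The corresponding question for noetherian rings is one of the test problems in [**GW**, Appendix]. As far as we know it has remained open even for fully bounded rings, where no supply of central or normal elements is available. The purpose of this paper is to settle that case.

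Throughout, *noetherian* and *artinian* refer to both sides. A prime noetherian ring $R$ is *bounded* if, for every regular element $a$, each of $aR$ and $Ra$ contains a nonzero ideal. An *FBN ring* is a noetherian ring all of whose prime factor rings are bounded. Noetherian PI rings, artinian rings and bounded hereditary noetherian prime rings are examples.

**Theorem 1.** *Every prime ideal of an FBN ring has finite height. In particular, FBN rings satisfy the descending chain condition on prime ideals.*

It follows that a semilocal FBN ring has finite Krull dimension (Corollary 7). One-sided hypotheses would not suffice: Jategaonkar constructed principal right ideal domains in which all right ideals are two-sided and which have infinite descending chains of primes [**Ja1**].

There is also a principal ideal theorem that requires no normality.

**Theorem 2.** *Let $a$ be a regular nonunit of a prime FBN ring $R$. There is a prime ideal $P$ such that $a$ is not regular modulo $P$ and $\operatorname{Kdim}R/P=\operatorname{Kdim}R/aR$. Every such $P$ has height one.*

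Chatters, Goldie, Hajarnavis and Lenagan proved a theorem of this kind for PI rings [**CGHL**]. Bell, Brown, Nazemian and Smertnig observed that their argument works for prime FBN rings in which each nonzero ideal contains a nonzero central element, and deduced that such rings have bounded factorizations [**BBNS**]. Corollary 11 removes the hypothesis on the centre.

We also show that the completion of an FBN ring at any ideal with artinian factor ring is noetherian (Theorem 9). For semimaximal ideals of PI rings this was a conjecture of Goldie, proved by Braun [**Br**]. Finally, the graph of links of an FBN ring is locally finite (Theorem 12).

Both Theorems 1 and 2 depend on the following substitute for the Artin–Rees lemma. Write $E_P$ for the injective hull of the right $R$-module $R/P$.

**Lemma 3.** *Let $P$ be a prime ideal of an FBN ring $R$, and suppose that $a\in R$ is not regular modulo $P$. If $I$ is an ideal contained in $Ra$, then each element of $E_P$ is killed by a power of $I$.*

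The lemma supplies elements $t$ that act locally nilpotently on $E_P$, and we then bound the size of $R$ at $P$ by that of $R/tR$. When $R/tR$ is finite dimensional, filtering by the powers of a non-normal element is a device of Farkas and Small [**FS**, Lemma 1.1]; see also [**GS**, Theorem 2]. Our dimension count adapts the one of Rentschler and Gabriel for polynomial rings [**RG**].

## Proof of Lemma 3 and Theorem 1

Modules and annihilators are on the right unless otherwise stated. Let $R$ be FBN and $M$ a finitely generated $R$-module. The following facts can be found in [**GW**, Chapters 9 and 15].

**(A)** $R/\operatorname{ann}M$ embeds in a finite direct sum of copies of $M$. In particular, if $R$ is prime and $M$ is torsion, then $\operatorname{ann}M\ne0$.

**(B)** $M$ has a finite series whose factors are isomorphic to uniform right ideals of prime factor rings of $R$.

**(C)** The Krull dimension of $M$ equals the classical Krull dimension of $R/\operatorname{ann}M$. In particular, a factor ring of $R$ has the same Krull dimension on both sides.

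A prime contains $\operatorname{ann}M$ if and only if it contains the annihilator of some factor in a given finite series of $M$. Moreover, for any prime $P$,
$$\operatorname{Hom}_R(M,E_P)\ne0\iff \operatorname{ann}M\subseteq P. \tag{$\dagger$}$$
Indeed, a nonzero submodule of $E_P$ meets $R/P$, so its annihilator lies in $P$. Conversely, a surjection $R/\operatorname{ann}M\to R/P$ extends by (A) to a nonzero map $M^k\to E_P$.

*Proof of Lemma 3.* Let $e\in E_P$ and $S=R/\operatorname{ann}(eR)$. By (A), we may regard $S_R$ as a submodule of some $E_P^k$. The left annihilators in $S$ of the powers of $a$ stabilize, so right multiplication by $a$ is injective on $Sa^m$ for some $m$. By induction $I^m\subseteq Ra^m$. Thus $a$ acts injectively on the image $Y$ of $I^m$ in $S$.

If $Y\neq0$, then $X=Y\cap(R/P)^k$ is nonzero, and so is a faithful $R/P$-module. By (A), $R/P$ embeds in a direct sum of copies of $X$. Hence $a$ has zero left annihilator in the prime noetherian ring $R/P$, and is therefore regular there. This contradiction shows that $Y=0$, whence $eI^m=0$. ∎

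Fix a prime $P$. For a finitely generated module $M$, let $h(M)$ be the supremum of the lengths $n$ of chains of primes
$$\operatorname{ann}M\subseteq Q_0\subsetneq\dots\subsetneq Q_n=P,$$
with $h(M)=-\infty$ if $\operatorname{ann}M\not\subseteq P$. Then $h(R)=\operatorname{ht}P$, and $h$ does not increase on passing to subfactors.

**Lemma 4.** *Let $M$ be a finitely generated module over an FBN ring.*

(1) *There is an integer $r$ such that, in any descending chain of submodules of $M$, at most $r$ factors have annihilator contained in a prime minimal over $\operatorname{ann}M$.*

(2) *If $h(M)\le d$ for an integer $d$, then all but at most $r$ of the factors $F$ in such a chain have $h(F)\le d-1$.*

*Proof.* Take a series as in (B), with factors $C_j\subseteq R/Q_j$ for $1\le j\le r$. A chain in $M$ induces a chain in each $C_j$, and its $i$th factor is filtered by the $i$th factors of the induced chains.

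Every proper factor module of $C_j$ is torsion over $R/Q_j$. Hence, with at most one exception, the factors of the chain in $C_j$ have annihilators strictly containing $Q_j$. Since $Q_j\supseteq\operatorname{ann}M$, these annihilators lie in no prime minimal over $\operatorname{ann}M$. This proves (1).

For each factor $F$ not counted in (1), any chain of primes over $\operatorname{ann}F$ can be lengthened by a prime minimal over $\operatorname{ann}M$. This gives (2). ∎

**Lemma 5.** *Let $V\subseteq U$ be ideals of an FBN ring $R$ with $h(U/V)\ge d+1$, where $d\ge0$. Then there is an infinite chain of ideals $U\supseteq U_0\supseteq U_1\supseteq\dots\supseteq V$ with $h(U_i/U_{i+1})\ge d$ for all $i$.*

*Proof.* Set $W=U/V$. Choose primes $Q\subsetneq Q'\subseteq P$ with $Q$ minimal over $\operatorname{ann}W$ and $\operatorname{ht}(P/Q')\ge d$. Some product $Q_1\cdots Q_s$ of primes minimal over $\operatorname{ann}W$ kills $W$. One of the bimodules $WQ_1\cdots Q_{j-1}/WQ_1\cdots Q_j$, say $W_0$, has annihilator contained in $Q$. This annihilator contains $Q_j$, so it equals $Q$. Thus $W_0$ is a faithful right module over $S=R/Q$.

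Suppose that a subbimodule $W_i\subseteq W_0$, faithful over $S$, has been chosen. By $(\dagger)$, applied to $S$, it has a nonzero image $M$ in the $S$-injective hull of $R/Q'$. This image is an essential extension of a torsion $S$-module and hence is torsion. Therefore $K=\operatorname{ann}_SM$ is nonzero.

Put $W_{i+1}=W_iK$. Since $S$ is prime, this subbimodule is again faithful. The module $W_i/W_{i+1}$ maps onto $M$, so its annihilator in $R$ lies in $Q'$. The ideals corresponding to the $W_i$ form the required chain. ∎

**Proposition 6.** *Let $P$ be a prime ideal of an FBN ring $R$. If $t\in R$ acts locally nilpotently on $E_P$, then $\operatorname{ht}P\le h(R/tR)+1$.*

*Proof.* For an ideal $U$ and $n\ge0$, define right ideals
$$(U:t^n)=\{r\in R: t^nr\in U\},\qquad U[n]=(U:t^n)+tR.$$
Since $U$ is a left ideal, $U[n]$ increases with $n$. Let $U[\infty]$ be its eventual value. For ideals $V\subseteq U$, set
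$$\delta(U,V)=\max\Big\{\max_{n\ge0}h\big(U[n]/V[n]\big),\ \ h\big(U[\infty]/V[\infty]\big)+1\Big\}.$$
All the modules here are subfactors of $R/tR$, so $\delta(R,0)\le h(R/tR)+1$. It therefore suffices to prove, by induction on $d\ge-1$, that
$$\delta(U,V)\le d\ \Longrightarrow\ h(U/V)\le d.$$

Let $d=-1$. By $(\dagger)$, no $U[n]/V[n]$ has a nonzero map to $E_P$, and we must show that $U/V$ has none. If it did, injectivity would give $e\in E_P$ with $eV=0$ and $eU\ne0$. As $et^n=0$ for large $n$, there is a largest $n\geq 0$ with $e(U\cap t^nR)\ne0$.

The homomorphism $(U:t^n)\to E_P$ given by $r\mapsto et^nr$ is then nonzero. It vanishes on $(V:t^n)$ and, by the choice of $n$, on $(U:t^n)\cap tR$. It thus induces a nonzero map on
$$\frac{(U:t^n)}{(V:t^n)+\big((U:t^n)\cap tR\big)}\cong U[n]/V[n],$$
which is a contradiction.

Now let $d\ge0$, and suppose that $\delta(U,V)\le d$ but $h(U/V)\ge d+1$. Take ideals $U_i$ as in Lemma 5 and put $F_{i,n}=U_i[n]/U_{i+1}[n]$. Choose $m$ such that $U[n]=U[\infty]$ and $V[n]=V[\infty]$ for all $n\ge m$.

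For $n\ge m$, each $F_{i,n}$ is a subfactor of $U[\infty]/V[\infty]$, so $h(F_{i,n})\le d-1$. Next apply Lemma 4(2) to the finitely many modules $U[n]/V[n]$ with $n<m$ or $n=\infty$. For all large $i$ it gives
$$h(F_{i,n})\le d-1\quad(n<m),\qquad h(F_{i,\infty})\le d-2.$$
For such $i$ we have $\delta(U_i,U_{i+1})\le d-1$. By induction $h(U_i/U_{i+1})\le d-1$, contrary to the choice of the $U_i$. ∎

*Proof of Theorem 1.* Suppose that $P$ has infinite height. By noetherian induction we may assume that the theorem holds in every proper factor ring of $R$. There are only finitely many minimal primes, so $P$ has infinite height modulo one of them. Hence $R$ is prime, and $P\ne0$.

Choose in turn a regular element $a\in P$, a nonzero ideal $I\subseteq Ra$ and a regular element $t\in I$. By Lemma 3, $t$ acts locally nilpotently on $E_P$. The ideal $\operatorname{ann}(R/tR)$ is nonzero, so $h(R/tR)<\infty$ by the inductive hypothesis. Proposition 6 now shows that $P$ has finite height, a contradiction. ∎

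**Corollary 7.** *Let $R$ be an FBN ring.*

(1) *If $R$ is semilocal, then its Krull dimension is finite.*

(2) *If $t\in J(R)$ and $\operatorname{Kdim}R/tR=n$ is finite, then $\operatorname{Kdim}R\le n+1$.*

*Proof.* By (C), we need only bound the heights of the maximal ideals $P$. Thus (1) follows from Theorem 1. For maximal $P$, the finitely generated submodules of $E_P$ have finite length [**Ja2**]. Hence any $t\in J(R)$ acts locally nilpotently on $E_P$, and (2) follows from Proposition 6. ∎

## Completions and the proof of Theorem 2

The element $a$ of Theorem 2 need not act locally nilpotently on $E_P$. We will isolate its nilpotent part by means of an idempotent in a completion of $R$. The next result is stated so as to cover that completion as well as the usual ones.

**Proposition 8.** *Let $R$ be an FBN ring and $B_1\leftarrow B_2\leftarrow\cdots$ a sequence of surjections of artinian rings. Suppose there are compatible homomorphisms $R\to B_n$ such that $B_n$ is the classical quotient ring of the image of $R$. Let $I$ be an ideal of $R$ with nilpotent image in each $B_n$, and assume that the modules $B_n/IB_n$ have bounded length. Put $\Lambda=\varprojlim B_n$. Then:*

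(1) *$K\Lambda=\Lambda K$ for every ideal $K$ of $R$.*

(2) *$I\Lambda\subseteq J(\Lambda)$, and $\Lambda/I\Lambda\cong B_n/IB_n$ for large $n$.*

(3) *$\Lambda$ is noetherian.*

*Proof.* Give $\Lambda$ the inverse limit topology. We first note that finitely generated one-sided ideals are closed. If $x$ is in the closure of $\sum_{i=1}^s x_i\Lambda$, then the solutions of $\sum x_iy_i=x$ in $B_n^s$ form a coset of a submodule of finite length. These cosets satisfy the Mittag-Leffler condition, so there is a solution in $\Lambda^s$.

For an ideal $K$ of $R$, both $KB_n$ and $B_nK$ are ideals [**MR**, Proposition 2.1.16], so they are equal. Since $K\Lambda$ and $\Lambda K$ are closed, (1) follows. So does (2), because the ideals $IB_n$ are nilpotent and the rings $B_n/IB_n$ stabilize.

For (3), it suffices by symmetry to work on the right. If $\Lambda$ is not right noetherian, choose an ideal $K$ of $R$ maximal such that $\Lambda/K\Lambda$ is not right noetherian.

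Suppose that $K_1K_2\subseteq K$ for ideals $K_1,K_2\supsetneq K$. Then $K_1\Lambda/K\Lambda$ is a finitely generated module over the right noetherian ring $\Lambda/K_2\Lambda$. As $\Lambda/K_1\Lambda$ is also right noetherian, so is $\Lambda/K\Lambda$, which is false. Thus $K$ is prime. By (2), $I\not\subseteq K$. Choose $t\in I$ regular modulo $K$, and an ideal $K'$ with
$$K\subsetneq K'\subseteq(tR+K)\cap(Rt+K).$$

As in the proof of Cohen's theorem, let $L$ be maximal among the right ideals of $\Lambda$ that contain $K\Lambda$ and are not finitely generated. We claim that $xt\in L$ implies $x\in L$. Otherwise $L+x\Lambda$ is finitely generated. The right ideal $\{\lambda:x\lambda\in L\}$ contains $K'\Lambda$, so it is finitely generated too. Then $(L+x\Lambda)/L$ is finitely presented, which forces $L$ to be finitely generated. This proves the claim.

It follows that
$$L\cap K'\Lambda\subseteq L\cap(\Lambda t+K\Lambda)=Lt+K\Lambda.$$
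Since $L/(L\cap K'\Lambda)$ is finitely generated, $L=L_0+Lt$ for some finitely generated right ideal $L_0$. Hence $L=L_0+Lt^n$ for all $n$. But $t^n\to0$ and $L_0$ is closed, so $L=L_0$, a contradiction. ∎

Taking $B_n=R/I^n$ gives the following.

**Theorem 9.** *If $I$ is an ideal of an FBN ring $R$ such that $R/I$ is artinian, then the $I$-adic completion of $R$ is noetherian.* ∎

We need one more known fact; see [**Go**] and [**KLS**]. Its last assertion comes from Small's theorem [**MR**, 4.1.4].

**(D)** Let $S$ be an FBN ring in which all nonzero right ideals have Krull dimension $\alpha$. Then $S$ has an artinian classical quotient ring, and $\operatorname{Kdim}S/Q=\alpha$ for each minimal prime $Q$. An element of $S$ is regular if and only if it is regular modulo every minimal prime.

Recall also that $\operatorname{Kdim}S/cS<\operatorname{Kdim}S$ whenever $c$ is regular in $S$.

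*Proof of Theorem 2.* Set $\alpha=\operatorname{Kdim}R/aR$. If $a$ is not regular modulo a prime $P$, then $(aR+P)/P$ contains no nonzero ideal. Hence $\operatorname{ann}(R/aR)\subseteq P$ and $\operatorname{Kdim}R/P\le\alpha$.

To see that equality is attained, take an $\alpha$-critical factor module $M$ of $R/aR$. By (A), the ring $S=R/\operatorname{ann}M$ satisfies the hypothesis of (D). Since $S/aS$ maps onto $M$, the element $a$ is not regular in $S$. So it is not regular modulo some minimal prime of $S$. This proves the first assertion of the theorem, and shows that
$$\alpha=\max\{\operatorname{Kdim}R/P : a\text{ is not regular modulo }P\}.$$
This formula is left-right symmetric, so $\operatorname{Kdim}R/Ra=\alpha$ as well. Intersecting the annihilators of $R/aR$ and of the left module $R/Ra$ gives an ideal $I$ with
$$I\subseteq aR\cap Ra,\qquad \operatorname{Kdim}R/I=\alpha.$$

Now fix any $P$ as in the statement. Then $I\subseteq P$, and $P\ne0$ because $a$ is regular. Put $E=E_P$, and set
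$$E_n=\{e\in E:eI^n=0\},\qquad S_n=R/\operatorname{ann}E_n.$$
By Lemma 3, $E=\bigcup E_n$. Nonzero finitely generated submodules of $E$ have Krull dimension at least $\alpha$. Every nonzero right ideal of $S_n$ maps nontrivially to $E$ and is killed by $I^n$, so it has dimension exactly $\alpha$. By (D), $S_n$ has an artinian quotient ring $B_n$.

The $S_n$-module $E_n$ is injective, hence divisible. It is torsionfree, since an element killed by a regular element generates a submodule of dimension less than $\alpha$. Thus $E_n$ is a faithful $B_n$-module.

As $B_nI^{n-1}=I^{n-1}B_n$, the subset $E_{n-1}$ is a $B_n$-submodule. The ring of operators that $B_n$ induces on it is artinian and lies between $S_{n-1}$ and $B_{n-1}$, so it equals $B_{n-1}$. We obtain surjections $B_n\to B_{n-1}$, and $\Lambda=\varprojlim B_n$ acts faithfully on $E$.

By (D), a finitely generated $S_n$-module of dimension less than $\alpha$ is killed by a regular element. If $C$ is a factor in a series (B) for $R/I$, then all proper factor modules of $C$ have dimension less than $\alpha$. Hence $C\otimes_RB_n$ is simple or zero. This bounds the length of $B_n/IB_n$, so Proposition 8 applies to $\Lambda$.

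By Fitting's lemma, $B_n$ has a unique idempotent $f_n$ commuting with $a$ such that $af_n$ is nilpotent and $a(1-f_n)$ is a unit of $(1-f_n)B_n(1-f_n)$. By uniqueness these define an idempotent $f\in\Lambda$. It commutes with $a$, and $1-f\in a\Lambda$. Put
$$A=f\Lambda f,\qquad N=\Lambda f.$$
Since $\Lambda$ is noetherian, $N$ is a noetherian right $A$-module. The main point is the following.

**Sublemma 10.** *For each nonzero ideal $Q$ of $R$, the right $A$-module $N/QN$ has finite length.*

*Proof.* Put $x=af$ and $H=fI\Lambda f$. By Proposition 8, $H$ is an ideal of $A$ contained in $J(A)$, the ring $A/H$ is artinian, and some power of $x$ lies in $H$. Since $I\subseteq aR\cap Ra$, we also have $H\subseteq xA\cap Ax$.

Call a submodule $L\subseteq N$ *saturated* if $N/L$ has zero socle. If $L$ is saturated and $yx\in L$, then $yH\subseteq L$, so $y\in L$. Therefore
$$L\cap NH\subseteq L\cap Nx=Lx.$$
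Suppose that a submodule $L'\subseteq L$ has the same image as $L$ in $N/NH$. Then $L=L'+Lx$. Iterating gives $L=L'+LH$, and so $L=L'$ by Nakayama's lemma. As $N/NH$ has finite length, the saturated submodules satisfy the descending chain condition.

Choose a regular element $b\in Q$. Since $Eb=E$ and $E$ is faithful, left multiplication by $b$ is injective on $\Lambda$. Let $L_i/b^iN$ be the largest submodule of finite length in $N/b^iN$. The $L_i$ form a descending chain of saturated submodules, so $L_i=L_{i+1}$ for some $i$. Thus $N/bN\cong b^iN/b^{i+1}N$ has finite length, and so does its factor $N/QN$. ∎

To finish the proof of Theorem 2, suppose that $Q$ is a prime with $0\ne Q\subsetneq P$. By the sublemma, the chain of right $A$-modules $I^sN+QN$ stabilizes. These are also finitely generated left $\Lambda$-modules, and $\Lambda I\subseteq J(\Lambda)$. Nakayama's lemma therefore gives $I^sN\subseteq QN$ for some $s$.

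Since $\operatorname{Kdim}R/Q>\alpha$, we have $I^s\not\subseteq Q$. Choose $c\in I^s$ regular modulo $Q$. The module $E'=\{e\in E:eQ=0\}$ is injective over $R/Q$, so $E'=E'c$. Consequently
$$E'f=E'cf\subseteq E'QN=0.$$
On the other hand, there is a nonzero $e\in R/P\subseteq E'$ with $ea=0$. Since $1-f\in a\Lambda$, it satisfies $ef=e$. This contradiction shows that $\operatorname{ht}P=1$. ∎

**Corollary 11.** *Every prime FBN ring $R$ has bounded factorizations. That is, for each regular $a\in R$ there is a bound on the integers $m$ for which $a$ is a product of $m$ nonunits.*

*Proof.* Let $a=a_1\cdots a_m$ be such a product. Each $a_i$ is invertible in the Goldie quotient ring, hence regular. The chain $R\supseteq a_1R\supseteq a_1a_2R\supseteq\dots\supseteq aR$ has factors $R/a_iR$. By Theorem 2, the annihilator of each factor lies in a prime of height one. Such a prime is minimal over the nonzero ideal $\operatorname{ann}(R/aR)$. Now apply Lemma 4(1) to $R/aR$. ∎

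## Links between prime ideals, and two examples

For primes $Q$ and $P$ of $R$, a *$(Q,P)$-bond* is a nonzero bimodule that is finitely generated and torsionfree both as a left $R/Q$-module and as a right $R/P$-module. There is a *link* $Q\rightsquigarrow P$ if $(Q\cap P)/QP$ has a factor bimodule that is a $(Q,P)$-bond.

Müller studied links as the obstructions to localization in FBN rings [**Mu**]. In a general noetherian ring, a prime can be linked to infinitely many others [**St**]. The argument of Lemma 3 shows that full boundedness prevents this.

**Theorem 12.** *For each prime $P$ of an FBN ring, there are only finitely many primes $Q$ with $Q\rightsquigarrow P$ or $P\rightsquigarrow Q$.*

*Proof.* By symmetry, it suffices to rule out an infinite set $X$ of primes $Q\rightsquigarrow P$. Pass to an infinite subset whose intersection $Q_0$ is maximal. Then every infinite subset of $X$ has intersection $Q_0$, and it follows that $Q_0$ is prime. We may assume that $Q_0\notin X$.

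Set $W=P/Q_0P$. For each $Q\in X$, the bimodule $W/QW$ has a $(Q,P)$-bond as a subfactor. Like any noetherian bimodule, $W$ has a finite series whose factors $D$ are bonds [**GW**, Chapter 8]. The bimodule $W/QW$ is filtered by images of the $D/QD$, and a nonzero subbimodule of a bond is a bond between the same primes. After shrinking $X$, we therefore find a single $D$ such that $D/QD$ has a $(Q,P)$-bond as a subfactor for all $Q\in X$. This $D$ must be a $(Q_0,P_0)$-bond for some prime $P_0\subseteq P$.

Pick $Q\in X$ and $b\in Q$ regular modulo $Q_0$. As $bD\cong D$ on the right, $D/bD$ is torsion over $R/P_0$, and hence so is $D/QD$. Thus $P_0\neq P$. Choose $a\in P$ regular modulo $P_0$. In the same way, $D/Da$ is a torsion left $R/Q_0$-module. So $ID\subseteq Da$ for some ideal $I\supsetneq Q_0$, and then $I^mD\subseteq Da^m$ for all $m$.

Given any $Q\in X$, let $\overline D$ be a factor bimodule of $D$ containing a $(Q,P)$-bond $C$. Since $\overline D$ is left noetherian, right multiplication by $a$ is injective on $\overline Da^m$ for some $m$. But $Ca=0$, so
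$$I^mC\subseteq C\cap\overline Da^m=0.$$
Hence $I\subseteq Q$ for all $Q\in X$, which contradicts $I\supsetneq Q_0$. ∎

We conclude with two examples that limit possible extensions. First, the artinian hypothesis in Theorem 9 is needed, as a familiar triangular ring shows. For a prime number $p$, the completion of $\left(\begin{smallmatrix}\mathbb Z&\mathbb Z\\0&\mathbb Z\end{smallmatrix}\right)$ at $\left(\begin{smallmatrix}p\mathbb Z&\mathbb Z\\0&0\end{smallmatrix}\right)$ is $\left(\begin{smallmatrix}\mathbb Z_p&\mathbb Z_p\\0&\mathbb Z\end{smallmatrix}\right)$, which is not right noetherian.

Second, in Theorem 2 the condition that $a$ is not regular modulo $P$ cannot be relaxed to $\operatorname{ann}(R/aR)\subseteq P$. By [**Na**, Appendix, Example 2], there is a commutative noetherian domain $C$ over a field $k$ with just two maximal ideals $\mathfrak m_1,\mathfrak m_2$, where $\operatorname{ht}\mathfrak m_i=i$ and $C/\mathfrak m_i=k$. Put $J=\mathfrak m_1\cap\mathfrak m_2$. Let $R$ consist of the matrices $(x_{ij})\in M_2(C)$ for which $x_{21}\in J$ and $x_{11}\in k+J$. This prime ring is a finite module over the noetherian central subring $k+J$, so it is FBN.

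Take $\pi\in\mathfrak m_1\smallsetminus\mathfrak m_2$ and $a=\operatorname{diag}(1,\pi)$. The module $R/aR\cong(J/\pi J,\ C/\pi C)$ has finite length, and one of its composition factors is $R/P$, where $P=\{(x_{ij})\in R:x_{11}\in J\}$. However, $P$ properly contains the nonzero prime $R\cap M_2(\mathfrak p)$ for any height one prime $\mathfrak p\subset\mathfrak m_2$.
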